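\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Complete minimal surfaces in codimension at least three]{Second variation of complete minimal surfaces in codimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every open subset of a Riemannian manifold of dimension at least five is shown to contain complete non-compact minimal surfaces of any prescribed finite index. In particular, the round $5$-sphere contains complete stable minimal surfaces.
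\end{abstract}

\maketitle

\section{Introduction}
Positive ambient curvature works against the stability of a minimal surface. A basic question about the second variation of area is whether, as happens for geodesics, it forces a stable surface to be small, and a complete surface of finite index to be compact. The question has two very different cases. In codimension one the Jacobi operator acts on a line bundle. In higher codimension it is a system, and much less is known.

For \emph{compact} surfaces, instability is known in every codimension in several situations. Simons \cite{Si} proved that round spheres contain no closed stable minimal submanifolds, and Micallef and Moore \cite{MM} proved that minimal $2$-spheres are unstable under positive isotropic curvature.

For \emph{complete surfaces in dimension three}, planes are the only stable ones in $\R^3$. This was proved in \cite{DP,FCS,P} in the two-sided case and by Ros \cite{R} in the one-sided case. When the scalar curvature has a positive lower bound, a complete two-sided minimal surface of finite index is compact \cite{FC,LR}. Urbano \cite{U} removed the two-sidedness assumption in $\s^3$, $\R\mathbb P^3$, $\s^2\times\R$ and $\s^2\times\s^1$: in these spaces every complete non-compact minimal surface has infinite index.

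For \emph{complete surfaces in higher codimension}, Micallef \cite{Mi} proved that oriented parabolic stable surfaces in $\R^4$ are holomorphic. The recent preprint \cite{R4} removes the parabolicity assumption and gives a non-holomorphic example in $\R^6$; earlier examples in higher dimensions are in \cite{AMP}. Under positive isotropic curvature, Fraser and Schoen \cite{FS} and Li and Wang \cite{LW} obtained systolic estimates and non-existence results which use the stability of finite coverings. In the unit sphere, Simons' test sections show that a stable surface satisfies $\int|\nabla f|^2\ge2\int f^2$ for every compactly supported function $f$. This excludes parabolic surfaces, but not general complete ones.

Here we prove that, from codimension three on, no assumption on the ambient curvature can give a compactness theorem of this kind. Our results are the following.
\begin{quote}
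\emph{Every open subset of a Riemannian manifold of dimension $n\ge5$ contains complete, non-compact, injectively immersed minimal surfaces of each finite index. There are stable ones both orientable and non-orientable.}
\end{quote}
\begin{quote}
\emph{For any metric on $\R^n$, $n\ge5$, every compact minimal surface with boundary, of index $k$ and nullity zero, is a smooth limit of pieces of complete minimal surfaces of index $k$.}
\end{quote}
In particular, the conclusion of Urbano's theorem fails in $\s^n$, $\R\mathbb P^n$, $\s^{n-1}\times\R$ and $\s^{n-1}\times\s^1$ for all $n\ge5$. The bound $n\geq5$ in the second statement is optimal (Remark~\ref{rem:sharp}). Our examples come with no bound on their genus or curvature, and we do not treat the case of $\s^4$.

The proof alternates two operations. The first pushes the boundary of a surface away, with no regard for stability. It is a version for curved metrics of the Riemann--Hilbert deformation of \cite{AF,ADFL}, and it uses Nadirashvili's Pythagorean estimate \cite{N}. The second restores the index by passing to a tree-like branched covering, which has a large spectral gap. Each branch point can move, and this creates a null direction for the second variation. The main point of the paper is that, with three normal directions available, branch points grouped in threes can be removed so that all these directions become strictly stable. To see it we compare area with energy, as in \cite{EM} (see also \cite{MSS}), and evaluate the effect of the classical Schiffer variations on the hexagonal torus.

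\section{Harmonic maps on bordered surfaces}
A \emph{bordered surface} is a compact connected surface with non-empty smooth boundary, orientable or not. Minimal immersions of a bordered surface are assumed to extend to a slightly larger open surface.

Let $P$ be a smooth linear operator of order $d\in\{1,2\}$ on a vector bundle over a connected open surface, whose principal part in isothermal coordinates is $\partial_{\bar z}$ or the Laplacian. Both $P$ and its adjoint have the unique continuation property \cite{Ar}. We use two standard consequences \cite{Ma,Be} on a bordered domain $X$.
\begin{enumerate}
\item[(E1)] $P:C^{m+d,\alpha}(X)\to C^{m,\alpha}(X)$ has a bounded right inverse, and $\|s\|_{H^d}\le C\|Ps\|_{L^2}$ for sections supported in $X$.
\item[(E2)] Given local solutions of $Ps=0$ around finitely many points, there is a solution on $X$ having the same jets at those points, up to any given order. If $d=2$, every homogeneous harmonic polynomial is the leading term of a local solution.
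\end{enumerate}

Let $(M,g)$ be a Riemannian manifold with curvature tensor $R$. We write $(\,,)$ for the complex bilinear extension of $g$, and call $v$ \emph{null} if $(v,v)=0$. Given a map $F$ from a surface to $M$ and a local complex coordinate $z$, put $\phi=\partial_zF$. A section $\beta$ of $F^*TM\otimes\C$ is \emph{holomorphic} if $\nabla_{\bar z}\beta=0$; locally there are holomorphic orthonormal frames. The map $F$ is harmonic if $\phi$ is holomorphic, and conformal if its Hopf differential $(\phi,\phi)dz^2$ vanishes. A conformal immersion is minimal if and only if it is harmonic. By the Bianchi identity, the linearization of $4\nabla_{\bar z}\phi$ is
\begin{equation}\label{eq:J}
JV=4\big(\nabla_z\nabla_{\bar z}V+R(V,\phi)\bar\phi\big).
\end{equation}
On a non-orientable surface, a quadratic differential is identified with its real part, which is a global tensor.

The first lemma removes simple branch points and prescribes the jets there.

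\begin{lemma}\label{lm:resolve}
Let $f:X_0\to M$ be a minimal immersion and $\pi:X\to X_0$ a conformal map from a bordered surface. Suppose that each critical point $p$ of $\pi$ is interior and is the origin of a coordinate $z$ with $\pi(-z)=\pi(z)$ and $\pi''(0)\neq0$. For each $p$ fix $c_p\in\C$ and a null vector $\nu_p\ne0$ normal to $f$ at $\pi(p)$. Then there is a smooth curve of conformal harmonic maps $F_\epsilon\in C^{4,\alpha}(X,M)$ with $F_0=f\circ\pi$ and
\[
\phi_\epsilon(p)=\epsilon\nu_p+O(\epsilon^2),\qquad(\nabla_z\phi_\epsilon,\nabla_z\phi_\epsilon)(p)=\epsilon^2c_p+O(\epsilon^3).
\]
\end{lemma}
\begin{proof}
By (E1), the harmonic maps near $F_0$ form a Banach manifold with tangent space $\ker J$. Let $\Pi$ be a bounded projection from the holomorphic quadratic differentials of class $C^{3,\alpha}$ onto those vanishing at every $p$. The vector $e=\nabla_z\phi_0(p)$ is non-zero, null and tangent to $f$. Using parallel transport to $F_0(p)$, write
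\[
\phi(p)=ae+a'\bar e+w,
\]
with $w$ normal to $f$, and let $w'$ be the normal part of $\nabla_z^2\phi(p)$. Define
\[
\Theta(F)=\big(\Pi((\phi,\phi)dz^2),\ (a,w,w')_p\big).
\]
As $F_0$ is even in $z$, we have $\phi_0(p)=\nabla^2_z\phi_0(p)=0$, so $\Theta(F_0)=0$. The differential $d\Theta(V)$ consists of $q\,dz^2$, where $q=2(\nabla_zV,\phi_0)$, and of the corresponding components of $\nabla_zV(p)$ and $\nabla_z^3V(p)$. We show that it has a bounded right inverse.

Let $x$ be a complex coordinate on $X_0$, $\sigma$ the second fundamental form of $f$, and $L$ the pull-back to $X$ of its Jacobi operator, written in the coordinate $z$. Decompose $V=u+2\re(\xi f_x)$ with $u$ normal. For a given holomorphic $q$, the equations $JV=0$ and $2(\nabla_zV,\phi_0)=q$ amount to
\[
|f_x|^2Lu=-4\re\big(\overline{(q/\pi')}\,\pi'\sigma_{xx}\big),\qquad
|f_x|^2\,\overline{\xi_{\bar z}}=\frac{q}{2\pi'}+\pi'(u,\sigma_{xx}).
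\]
Indeed, the first is the linearization of $\tfrac12(|\phi|^4-|(\phi,\phi)|^2)\operatorname{tr}\sigma=|\phi|^2\sigma_{z\bar z}-\re(\overline{(\phi,\phi)}\sigma_{zz})$, and the tangent part of $JV$ vanishes because $q$ is holomorphic. If $q(p)=0$ for all $p$, the right hand sides are regular, and (E1) solves the two equations in turn.

When $q=0$, (E2) gives three kinds of solutions, with zero jets at the other critical points:
\begin{itemize}
\item $u=O(|z|^3)$ with arbitrary $\nabla_z^3u(p)$, and $\xi=O(|z|^4)$;
\item $u=O(|z|)$ with arbitrary $\nabla_zu(p)$, and $\xi=O(|z|^2)$;
\item $u=0$, and $\xi$ holomorphic with arbitrary $\xi_z(p)$.
\end{itemize}
They prescribe $w'$, $w$ and $a$ in a triangular way, which gives the right inverse.

Choose normal vectors $\nu_p'$ with $(\nu_p,\nu_p')=-c_p$. The implicit function theorem gives a curve with $\Theta(F_\epsilon)=(0,(0,\epsilon\nu_p,\epsilon\nu_p')_p)$. Now $\phi_\epsilon(p)=a'\bar e+\epsilon\nu_p$ is null. Hence the Hopf differential is fixed by $\Pi$, and so it vanishes. From $(\phi_\epsilon,\nabla_z\phi_\epsilon)=0$ we get $a'=O(\epsilon^2)$. Finally, at $p$,
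\[
(\nabla_z\phi_\epsilon,\nabla_z\phi_\epsilon)=-(\phi_\epsilon,\nabla_z^2\phi_\epsilon)=\epsilon^2c_p+O(\epsilon^3).\qedhere
\]
\end{proof}

The second lemma moves the boundary away by an amount which does not depend on the surface. The Euclidean norm of a point of $\R^n$ is denoted by $|\cdot|_0$.

\begin{lemma}\label{lm:long}
Let $g$ be a metric on $\R^n$, $n\ge5$, and $r_0>0$. There are $\delta_0,c_0,C_0>0$ with the following property. Let $F_0:X\to(\R^n,g)$ be a minimal immersion of a bordered surface with $|F_0|_0\le r_0$, let $K\subset\operatorname{int}X$ be compact, and let $0<\delta\le\delta_0$. Then there are a bordered domain $X'\subset X$ containing $K$ in its interior and minimal immersions $F_N:X'\to(\R^n,g)$, converging smoothly to $F_0$ near $K$ as $N\to\infty$, such that
\[
\dist_{F_N}(K,\partial X')\ge c_0\delta,\qquad\sup|F_N|_0^2\le\sup|F_0|_0^2+C_0\delta^2.
\]
\end{lemma}
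\begin{proof}
Constants $C$ depend only on $g$ and $r_0$. Constants $C_*$ and $c_*>0$ may depend on all the data except $N$, which is a large multiple of $4$.

Obtain $X'$ by removing thin collars from $X$, so that each boundary circle is $\{t=0\}$ in a conformal annulus $\{\zeta=t+i\theta:|t|\le T\}$ disjoint from $K$, with $X'$ on the side $t\le0$. All these annuli are treated at the same time. Let $E(y):\R^n\to T_y\R^n$ be an orthonormal frame, with connection form $\nabla_{Ea}(Eb)=E\,\omega_y(a)b$ for constant $b$. Put
\[
\varphi_0=E(F_0)^{-1}\partial_\zeta F_0,\qquad\omega_0=\omega_{F_0}(\bar\varphi_0).
\]
In this frame, holomorphic means $v_{\bar\zeta}+\omega_0v=0$.

\emph{Step 1: a null direction.} After decreasing $T$, there is a holomorphic $v$ on the annulus with
\begin{equation}\label{eq:v}
\begin{gathered}
(v,v)=(v,\varphi_0)=0,\qquad\tfrac12\le|v|\le2,\\
|(v,\bar\varphi_0)|\le\tfrac12|v||\varphi_0|,\qquad|F_0\cdot E(F_0)v|\le\delta,
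\end{gathered}
\end{equation}
where the dot is the Euclidean product. To see this, note that the normal bundle along $t=0$ is trivial of rank at least three. On it, approximate $b\mapsto F_0\cdot Eb$ by a nowhere zero functional, and choose an orthonormal pair $n_1,n_2$ in its kernel. Holomorphic bundles on an annulus are trivial, so we can approximate $(n_1\pm in_2)/\sqrt2$ and $\bar\varphi_0$ along $t=0$ by holomorphic sections $v_\pm$ and $v_0$. Subtract multiples of $v_0$ from $v_\pm$ to get $(v_\pm,\varphi_0)=0$. Then take $v=v_++\kappa v_-$, where $\kappa$ is the small root of $(v,v)=0$.

The section $\psi=\varphi_0+\delta Ne^{N\zeta}v$ is holomorphic and null, and
\begin{equation}\label{eq:psi}
|\psi|\ge\tfrac12|\varphi_0|+\tfrac14\delta Ne^{Nt}.
\end{equation}

\emph{Step 2: a first order system.} We look for $F=F_0+\eta$ and $\varphi=e^\Xi\psi$, with $\Xi\in\mathfrak{so}(n,\C)$, such that
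\begin{equation}\label{eq:system}
F_t=2\re E(F)\varphi,\qquad\varphi_{\bar\zeta}+\omega_F(\bar\varphi)\varphi=0.
\end{equation}
Such a $\varphi$ is automatically null. It is enough that $Z=(\eta,\Xi)$ solve
\begin{align*}
\eta_t&=2\re\big[E(F_0+\eta)e^\Xi\psi-E(F_0)\varphi_0\big],\\
\Xi_{\bar\zeta}&=\frac{\ad\Xi}{e^{\ad\Xi}-1}\Big[e^\Xi\omega_0e^{-\Xi}-\omega_{F_0+\eta}\big(\overline{e^\Xi\psi}\big)\Big].
\end{align*}
Each right hand side has the form $\mathcal A(\zeta,Z)+\delta Ne^{Nt}\mathcal B(\zeta,N\theta,Z)$. Here $\mathcal A$ and $\mathcal B$ are smooth and independent of $N$, and $\mathcal A(\zeta,0)=0$. For small $Z$, the function $\mathcal B$ and its derivatives in the last two arguments are bounded by constants $C$.

Multiply the right hand sides by a cut-off $\chi(t)$ supported in $(-T,2/N)$, equal to $1$ on $[-T/2,1/N]$, with $|\chi^{(j)}|\le CN^j$. Use the norm
\[
\|Z\|=\max_{j\le4}\ \sup_{-T\le t\le2/N}N^{-j}e^{-Nt/2}|D^jZ|.
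\]
Integrate the first equation from $t=-T$. In the second, convolve the terms $\mathcal A$ and $\mathcal B$ respectively with
\[
k_0=\frac{e^{N\zeta/2}}{\pi(e^\zeta-1)},\qquad k_1=\frac{4(e^{3N\zeta/4}-e^{N\zeta/2})}{\pi N(e^\zeta-1)^2}.
\]
Both are fundamental solutions of $\partial_{\bar\zeta}$ on the cylinder. For $|t|\le1$ and $|\theta|\le\pi$,
\[
|k_0|\le\frac{Ce^{Nt/2}}{|\zeta|},\qquad|k_1|\le\frac{C\max(e^{Nt/2},e^{3Nt/4})}{|\zeta|(1+N|\zeta|)}.
\]
Thus convolution with $k_0$ has norm at most $C\sqrt T$. If $|h|\le Ne^{Nt}$ and $h$ is supported where $\chi$ is, then
\[
e^{-Nt/2}|k_1*h|(\zeta)\le C\int_{t'\le2/N}\frac{Ne^{Nt'/4}\,dt'd\theta'}{|\zeta-\zeta'|(1+N|\zeta-\zeta'|)}\le C.
\]
Derivatives commute with these convolutions, and integration in $t$ has norm at most $C/N$. The resulting map therefore sends $0$ to an element of norm at most $C\delta$. On a small ball its Lipschitz constant is at most $C_*(\sqrt T+1/N)+C\delta$, where this $C_*$ does not increase as $T$ decreases. Choose $\delta_0$ small, then $T$ small, then $N$ large. We get a fixed point with
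\begin{equation}\label{eq:Z}
\|Z\|\le C\delta.
\end{equation}
It is smooth by the usual bootstrap, and \eqref{eq:system} holds for $-T/2\le t\le1/N$.

\emph{Step 3: an approximate solution.} Put $a=2\re\varphi$, $b=-2\im\varphi$ and $e=E(F)^{-1}F_\theta-b$. The imaginary part of the second equation in \eqref{eq:system} reads $b_t+\omega(a)b=a_\theta+\omega(b)a$. Subtracting it from $\nabla_tF_\theta=\nabla_\theta F_t$ gives
\[
e_t=\omega(e)a-\omega(a)e.
\]
At $t=-T/2$, $e$ is exponentially small in $N$ by \eqref{eq:Z}. Also $\int|a|\,dt\le C_*$, and the derivatives of $a$ and $F$ grow polynomially in $N$. By Gronwall's inequality, $e=O(e^{-c_*N})$ in $C^2$.

Let $\tilde F=F_0+\chi_1(t)\eta$, where $\chi_1=0$ for $t\le-T/2$ and $\chi_1=1$ for $t\ge-T/4$. Extend it by $F_0$ to $X_N=X'\cup\{0\le t\le1/N\}$. On the annuli $E^{-1}\tilde F_\zeta=\varphi+O(e^{-c_*N})$. By \eqref{eq:psi}, $\tilde F$ is an immersion, and its Hopf differential and mean curvature are $O(e^{-c_*N})$ in $C^1$.

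\emph{Step 4: the correction.} Let $L_N$ be the Jacobi operator of $\tilde F$, with the normal Laplacian taken in the conformal structure of $X$, and multiplied by the conformal factor. It is formally self-adjoint. Up to that factor and to exponentially small coefficients, it is the linearized mean curvature. We claim that
\begin{equation}\label{eq:carleman}
\|s\|_{L^2}\le e^{C_*N^{3/4}}\|L_Ns\|_{L^2}
\end{equation}
for normal sections supported in the interior of $X_N$.

View $s$ as an $\R^n$-valued function by means of $E$, and let $h=N^{-7/8}$. We have $|\varphi|\le C_*N$ and $|D^j\varphi|\le C_*N^j|\varphi|$. Moreover $\tilde F\to F_0$ in $C^4$ on $t\le-h$. Hence, on the annuli,
\[
|\Delta s|\le|L_Ns|+C_*\Lambda(|Ds|+\Lambda|s|),
\]
where $\Lambda=N$ for $t\ge-h$ and $\Lambda=1$ otherwise. Take the weight
\[
\Phi=\tau(t+T)^2+N^{5/2}(t+h)_+^2.
\]
If $s$ is supported in $-T<t<1/N$, H\"ormander's inequality \cite{H} applied to $s_\zeta$ gives
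\[
2\int\Phi''|Ds|^2e^{2\Phi}\le\int|\Delta s|^2e^{2\Phi}.
\]
Since $\Phi$ is increasing, integration from $t=1/N$ gives
\[
\int_{t\ge-l}|s|^2e^{2\Phi}\le4l^2\int_{t\ge-l}|Ds|^2e^{2\Phi}\qquad(l=h,T).
\]
As $N^4h^2=N^{9/4}$, the lower order terms are absorbed when $\tau$ and $N$ are large. We obtain $\int(|s|^2+|Ds|^2)e^{2\Phi}\le\int|L_Ns|^2e^{2\Phi}$.

For a general $s$, apply this after cutting off in $-T<t<-3T/4$. Let $A$ be the union of the regions $t\ge-T/2$. Since $\sup\Phi\le C_*\tau+4N^{3/4}$,
\[
\|s\|_{H^1(A)}\le e^{C_*(\tau+N^{3/4})}\|L_Ns\|_{L^2}+C_*e^{-\tau T^2/8}\|s\|_{H^1(X_N)}.
\]
Cutting off in $-T/2<t<-T/4$ and using (E1) for $F_0$, we also have
\[
\|s\|_{H^1(X_N\setminus A)}\le C_*\big(\|L_Ns\|_{L^2}+\|s\|_{H^1(A)}\big).
\]
Fixing $\tau$ large proves \eqref{eq:carleman}.

By duality, $L_N$ has a right inverse on $L^2(X_N)$ with the same bound. Extension of the data and interior Schauder estimates cost only powers of $N$. So on $X'\cup\{0\le t\le1/(2N)\}$ there is a right inverse $C^{0,\alpha}\to C^{2,\alpha}$ of norm $e^{o(N)}$. The nonlinear terms of the minimal surface equation for $\tilde F+Es$ are bounded by powers of $N$, on a ball whose radius is a power of $N$. The contraction principle now gives a minimal immersion $F_N=\tilde F+Es$ with $s=O(e^{-c_*N})$ in $C^{2,\alpha}$. By elliptic regularity it converges smoothly to $F_0$ near $K$.

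Every path from $K$ to $\partial X'$ crosses a region $-1/N\le t\le0$, and by \eqref{eq:psi} it has length at least $c_0\delta$ there. Finally, integrating the equation for $\eta$ and using \eqref{eq:Z},
\[
\eta=2\delta\re\big(e^{N\zeta}E(F_0)v\big)+O(\delta^2)+o(1),
\]
with $|O(\delta^2)|\le C\delta^2$. The last inequality in \eqref{eq:v} then gives the bound on $|F_N|_0^2$.
\end{proof}

\section{Jacobi operator near a branched covering}
For a minimal immersion $F$ and a normal section $s$, the second variation of area is
\[
Q(s)=\int|\nabla^\perp s|^2-|\langle\sigma,s\rangle|^2-\sum_i\langle R(s,e_i)e_i,s\rangle.
\]
We write $Q_Y$ for the same integral over a domain $Y$, with no boundary condition. The index and the nullity of a bordered surface refer to the Dirichlet problem. The index of an open surface is the supremum of the indices of its compact domains, and \emph{stable} means of index zero.

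Let $F$ be conformal and let $V$ be any section of $F^*TM$. Define
\begin{align*}
I(V)&=\int\Big(|\nabla V|^2-\sum_{i=1}^2\langle R(V,\partial_iF)\partial_iF,V\rangle\Big),\\
B(V)&=I(V)-8\int\frac{|(\nabla_zV,\phi)|^2}{|\phi|^2},
\end{align*}
with derivatives and integrals taken in isothermal coordinates. The energy density is $2|\phi|^2$ and the area density is $2(|\phi|^4-|(\phi,\phi)|^2)^{1/2}$. So $I$ is the second variation of energy and $B$ is that of area (compare \cite{EM}). Consequently the Euler--Lagrange operator of $B$ annihilates tangent fields, and $B(V)=Q_Y(V^\perp)$ whenever the tangent part of $V$ vanishes on $\partial Y$.

We next describe the model. Let $\rho=e^{2\pi i/3}$, let $\T=\C/(\mathbb Z+\mathbb Z\rho)$, and let $\wp$ and $\zeta_W$ be its Weierstrass functions. The half periods are $p_j=\rho^j/2$, $j=0,1,2$. As $\wp(\rho z)=\rho\wp(z)$,
\[
\wp(p_i-p_j)=\rho^{-i-j}\wp(p_0)\qquad(i\ne j).
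\]
Put $\kappa=\pi/\operatorname{Area}(\T)$. By the hexagonal symmetry, $\zeta_W(z)-\kappa\bar z$ is periodic and $\zeta_W(z)=1/z+O(z^5)$.

Write $\R^n=\C\times\R^{n-2}$, and call the factors horizontal and vertical. Since $n\ge5$, there are orthonormal vertical vectors $E_1,E_2,E_3$. Let $m=(E_1+iE_2)/\sqrt2$. Fix $\lambda>0$ so small that $d_0=3\lambda^2\wp(p_0)$ satisfies $|d_0|<\kappa$, and define
\[
v_j=m+\sqrt2\,\lambda\rho^jE_3-\lambda^2\rho^{2j}\bar m.
\]
Then $(v_i,v_j)=-\lambda^2(\rho^i-\rho^j)^2$. Thus the $v_j$ are null, and
\begin{equation}\label{eq:vij}
(v_i,v_j)\,\wp(p_i-p_j)=d_0\qquad(i\neq j).
\end{equation}

For large $R_0$, let $Y=\{|\wp|\le R_0\}$. It is a double covering of the disc $\{|x|\le R_0\}$, branched at the three points $p_j$. Fix disjoint small discs $D_j$ centered at $p_j$, with union $D$, and cut-off functions $\chi_j$ supported in $D_j$ and equal to $1$ near $p_j$. On $D_j$ the flat coordinate $z$ is taken with origin $p_j$. For $a\in\C^3$ and $U\in H^1(Y,\R^{n-2})$, put
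\begin{gather*}
P_a=\sum_j2\re(a_j\chi_jv_j/z),\\
\mathcal E(U,a)=\int_Y|DU|^2-\int_Y\langle\Delta P_a,2U+P_a\rangle+8\pi\re\Big(d_0\sum_ja_j^2\Big).
\end{gather*}
Here $\Delta P_a$ is the pointwise Laplacian, which vanishes near the $p_j$.

\begin{lemma}\label{lm:model}
If $R_0$ is large, there is $c>0$ such that
\[
\mathcal E(U,a)\ge c\Big(\int_Y|DU|^2+|a|^2\Big).
\]
\end{lemma}
\begin{proof}
Let $b_j=a_jv_j$ and
\[
H_a=2\re\sum_jb_j\big(\zeta_W(z-p_j)-\kappa\,\overline{(z-p_j)}\big).
\]
The function $U_a=H_a-P_a$ is smooth on $\T$, and $\Delta U_a=-\Delta P_a$. Let $\mathcal E_\T$ be the form $\mathcal E$ with $\T$ in place of $Y$. Green's formula around the poles gives
\[
\int_\T|DU_a|^2-\int_\T\langle\Delta P_a,2U_a+P_a\rangle=-\int_\T\langle\Delta P_a,H_a\rangle=-8\pi\re\sum_i(b_i,\partial_zU_a(p_i)).
\]
Also $\partial_zU_a(p_i)=-\sum_{j\ne i}b_j\wp(p_i-p_j)-\kappa\sum_j\bar b_j$. With $A_l=\sum_j\rho^{jl}a_j$, identity \eqref{eq:vij} yields
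\[
\frac1{8\pi}\mathcal E_\T(U_a,a)=\kappa\big(|A_0|^2+2\lambda^2|A_1|^2+\lambda^4|A_2|^2\big)+\re(d_0A_0^2).
\]
This is positive definite in $a$, because $|d_0|<\kappa$.

The hole $O=\T\setminus Y$ is nearly a round disc of radius $R_0^{-1/2}$. So $U'=U-U_a$ extends to $O$ with $\|DU'\|_{L^2(O)}\le C\|DU'\|_{L^2(Y)}$, where $C$ is independent of $R_0$. Then
\[
\mathcal E(U,a)=\mathcal E_\T(U_a,a)+\int_Y|DU'|^2-\int_O\langle DU_a,DU_a+2DU'\rangle.
\]
Since $\|DU_a\|_{L^2(O)}\le CR_0^{-1/2}|a|$, the last term is absorbed.
\end{proof}

From now on $R_0$ is fixed. The next lemma identifies $\mathcal E$ with the limit of the second variation, when the branch points are removed in the directions $v_j$.

\begin{lemma}\label{lm:local}
Let $g_i$ be metrics converging smoothly to the Euclidean one on the ball of radius $2R_0$. Let $F_i:Y\to(\R^n,g_i)$ be conformal harmonic maps converging smoothly to $(\wp,0)$. Suppose that, for some $\epsilon_i>0$ and each $j$,
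\begin{equation}\label{eq:jets}
\epsilon_i^{-1}\phi_i(p_j)\to v_j,\qquad\epsilon_i^{-2}(\nabla_z\phi_i,\nabla_z\phi_i)(p_j)\to-2d_0.
\end{equation}
Then $F_i$ is an immersion for large $i$. Moreover, for every smooth normal section $s$ there is $u\in H^1(Y)$ with $u=|s|$ on $\partial Y$ and
\[
Q_Y(s)\ge c\int_Y|Du|^2-o(1)\int_Yu^2.
\]
The constant $c>0$ depends only on the model, and $o(1)\to0$ uniformly in $s$.
\end{lemma}
\begin{proof}
We drop the index $i$. Trivialize $F^*T\R^n$ by orthonormal frames which converge to the standard one and whose first two vectors are tangent to $F$ along $\partial Y$. Sections then split as $U=(U^h,U^v)\in\C\times\R^{n-2}$.

On $D_j$ take holomorphic orthonormal frames converging to the standard one. Let $\beta$ be the section with constant coefficients in such a frame for which $\epsilon\beta(p_j)=\phi(p_j)$. It is null, and
\[
\phi=\epsilon\beta+z\gamma
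\]
with $\gamma$ holomorphic. Now $\beta$ converges to the vertical vector $v_j$, and $\gamma$ converges to a nowhere zero horizontal field. Hence $\phi\neq0$, and $F$ is an immersion.

We first choose the tangent part of the variation. Solving a Cauchy--Riemann equation on $D$, add to $s$ a smooth tangent field with interior support, so that the sum $V$ satisfies $(\nabla_zV,\phi)=0$ on $D$. Let $\mathcal W\subset H^1_0(Y,\C)$ consist of the functions which are holomorphic on $D$. For $W\in\mathcal W$ define
\[
T=2\re\frac{W\phi}{\wp'},\qquad a_j=\frac{\epsilon W(p_j)}{\wp''(p_j)},\qquad P=\sum_j2\re\frac{a_j\chi_j\beta}{z}.
\]
The field $T$ is tangent, and $(\nabla_zT,\phi)=0$ on $D$ away from the $p_j$. With $c_j=a_j/\epsilon$, on $D_j$ we have
\[
T-P=2\re\Big[\Big(\frac W{\wp'}-\frac{c_j\chi_j}z\Big)\phi+c_j\chi_j\gamma\Big].
\]
So $T-P$ is smooth in $D$, and the operators $W\mapsto T-P\in H^1$ converge in norm to $W\mapsto(W,0)$. We can therefore choose $W$ so that $U=V+T-P$ has $U^h$ orthogonal to $\mathcal W$ in $H^1_0$. Note that $U=s$ on $\partial Y$. The map $\partial_{\bar z}:H^1_0(Y)\to L^2(D)$ is onto, with kernel $\mathcal W$. Therefore
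\begin{equation}\label{eq:gauge}
\|U^h\|_{H^1}\le C\|U^h_{\bar z}\|_{L^2(D)}.
\end{equation}

Now we evaluate $B$ on the singular field $S=V+T=U+P$ in two ways. A subscript $r$ means that the discs $|z|<r$ are removed. If $Z=2\re(h/z)$ with $h$ holomorphic and null, and $Z'$ is smooth, then Taylor expansion and the identity $|Z|^2=2|h|^2/|z|^2$ give
\begin{equation}\label{eq:residue}
\begin{aligned}
-\oint_{|z|=r}\langle\nabla_rZ,Z'\rangle&=4\pi\re(h,\nabla_zZ')(0)+O(r),\\
-\oint_{|z|=r}\langle\nabla_rZ,Z\rangle&=4\pi|h(0)|^2r^{-2}+O(r^2).
\end{aligned}
\end{equation}
Both $T$ and $P$ have this form near $p_j$, with $h(0)=b_j:=a_j\phi(p_j)/\epsilon$.

Since $T$ is tangent and $(\nabla_zT,\phi)=0$ near the $p_j$, the terms $B_r(V,T)$ and $B_r(T,T)$ reduce to the boundary integrals \eqref{eq:residue}. As $(b_j,\nabla_zV(p_j))=0$, we get
\[
B_r(S)=Q_Y(s)+4\pi r^{-2}\sum_j|b_j|^2+O(r).
\]
On the other hand, $(\nabla_zS,\phi)=0$ on $D$ and $S=U$ outside $D$. Integrating by parts the terms of $I_r(U+P)$ which contain $P$, comparing, and letting $r\to0$, we find
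\begin{equation}\label{eq:exact}
\begin{aligned}
Q_Y(s)={}&I(U)-8\int_{Y\setminus D}\frac{|(\nabla_zU,\phi)|^2}{|\phi|^2}-\int_Y\langle JP,2U+P\rangle\\
&+8\pi\re\sum_j(b_j,\nabla_zU(p_j)).
\end{aligned}
\end{equation}

By \eqref{eq:J}, $J(\beta/z)=4R(\beta,\gamma)\bar\phi$. So $JP$ is bounded and $\sup|JP-\Delta P_a|=o(1)|a|$. To compute the last term of \eqref{eq:exact}, observe that $\beta$ and $\phi$ are null. This gives
\[
(\beta,\phi)=-\frac{z^2(\gamma,\gamma)}{2\epsilon},\qquad(\nabla_z\beta,\phi)=z(\nabla_z\beta,\gamma).
\]
Near $p_j$, then,
\[
(\nabla_zU,\phi)=-(\nabla_zP,\phi)=-a_j\Big[\frac{(\gamma,\gamma)}{2\epsilon}+(\nabla_z\beta,\gamma)\Big].
\]
At $p_j$ we have $\nabla_z\phi=\epsilon\nabla_z\beta+\gamma$. Using \eqref{eq:jets},
\[
(b_j,\nabla_zU)=-\frac{a_j^2}{2\epsilon^2}(\nabla_z\phi,\nabla_z\phi)+\frac{a_j^2}2(\nabla_z\beta,\nabla_z\beta)=(d_0+o(1))a_j^2.
\]

On $Y\setminus D$ the integrand $8|(\nabla_zU,\phi)|^2/|\phi|^2$ tends, as a quadratic form, to $4|U^h_{\bar z}|^2$. Also $\int_Y|DU^h|^2=4\int_Y|U^h_{\bar z}|^2$, because $U^h\in H^1_0$. So \eqref{eq:exact} becomes
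\[
Q_Y(s)=\mathcal E(U^v,a)+4\int_D|U^h_{\bar z}|^2+o(1)\big(\|U\|_{H^1}^2+|a|^2\big).
\]
By Lemma~\ref{lm:model} and \eqref{eq:gauge}, the function $u=|U|$ has the required property.
\end{proof}

\section{Main results and their proofs}
We begin with the operation which restores the index. The surface $X$ below may have arbitrarily large index.

\begin{proposition}\label{pr:stab}
Let $f:X\to(\R^n,g)$, $n\ge5$, be a minimal immersion of a bordered surface. Let $\Sigma\subset\operatorname{int}X$ be a bordered domain of index $k$ and nullity zero, and let $\ell<\dist_f(\Sigma,\partial X)$. Then there are a bordered surface $\Sigma'$ containing $\Sigma$ in its interior, orientable if $X$ is, and an injective minimal immersion $F:\Sigma'\to(\R^n,g)$ of index $k$ and nullity zero, with
\[
\dist_F(\Sigma,\partial\Sigma')>\ell.
\]
We can take $F$ arbitrarily close to $f$ in $C^\infty(\Sigma)$, with image in any given neighborhood of $f(X)$.
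\end{proposition}
\begin{proof}
\emph{Step 1: the covering.} In the unit disc $\mathbb D$, fix three disjoint closed discs $O_1,O_2,O_3$. In the interior of each, fix two disjoint closed round discs, and identify them by similarities with $\{|x|\le R_0\}$. Each $O_i$ then contains six marked points, corresponding to the values $\wp(p_j)$. Let $\hat O_i\to O_i$ be the double covering branched over them. It contains two copies of $Y$, and its boundary consists of two copies of $\partial O_i$.

For small $r>0$, take a maximal set of points of $X$ at distance at least $4r$ from each other and from $\partial X\cup\partial\Sigma$. Around each point place a conformal copy of $\mathbb D$ of radius $r(1+o(1))$, obtained by translation and dilation in a fixed finite isothermal atlas. We call these discs \emph{cells}.

Consider the free product of groups of order two, with one factor for each of the discs $O_i$ in each cell. Its Cayley graph is a tree whose edges are labelled by these discs. Delete the edges at the identity whose labels lie in $\Sigma$, and keep the component of the identity. Take one copy of $X$ for each vertex. For each edge, replace the two corresponding copies of its label $O_i$ by $\hat O_i$.

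This gives a connected branched covering $\pi:\tilde X\to X$. We identify $\Sigma$ with its copy at the identity. The closed $\ell'$-neighborhood of $\Sigma$ in $\tilde X$ is compact and misses $\partial\tilde X$, for any $\ell'$ with $\ell<\ell'<\dist_f(\Sigma,\partial X)$.

Let $\mu$ be the pulled back area, except on the copies of $Y$, where we use $r^2$ times the flat area of $Y$. For compactly supported $u\in H^1(\tilde X)$ we claim that
\begin{equation}\label{eq:gap}
\int_{\tilde X\setminus\Sigma}u^2\,d\mu+r\int_{\partial\Sigma}u^2\le Cr^2\int_{\tilde X\setminus\Sigma}|\nabla u|^2,
\end{equation}
with $C$ independent of $r$.

Indeed, outside $\Sigma$ every component of the preimage of a cell is a copy of one fixed surface. It is made of pieces $\mathbb D\setminus\bigcup O_i$, indexed by the vertices of the $3$-regular tree, and pieces $\hat O_i$, indexed by its edges. Let $u_\alpha$ be the means of $u$ over the vertex pieces. The spectral gap of the tree gives
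\[
(3-2\sqrt2)\sum_\alpha u_\alpha^2\le\sum_{\text{edges }\alpha\beta}(u_\alpha-u_\beta)^2.
\]
The Poincar\'e inequality on each edge piece together with its two neighbors bounds the right hand side, and also the deviation of $u$ from its means, by the Dirichlet integral. This proves the bound for $\int u^2d\mu$ over these components. Every other point of $\tilde X\setminus\Sigma$ is within distance $Cr$ of one of them, inside its own copy of $X$ and outside $\Sigma$. The Poincar\'e and trace inequalities at scale $r$ complete the proof of \eqref{eq:gap}.

\emph{Step 2: removing the branch points.} Choose a bordered domain $\hat X\subset\operatorname{int}\tilde X$ which contains the closed $\ell'$-neighborhood of $\Sigma$ in its interior, and whose boundary misses the copies of $Y$. Consider one such copy. After rescaling $g$ and choosing adapted normal coordinates, $f\circ\pi|_Y$ converges smoothly to $(\wp,0)$ as $r\to0$, uniformly over all copies.

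Apply Lemma~\ref{lm:resolve} on $\hat X$. At the point $p_j$ of each copy choose the data so that, after this rescaling, $c_{p_j}=-2d_0$ and $\nu_{p_j}\to v_j$. Shrink $\hat X$ slightly, so that $F_\epsilon\to f\circ\pi$ smoothly on it. Take $\epsilon$ sufficiently small in terms of $r$. Then Lemma~\ref{lm:local} applies on all copies of $Y$, with an error $o(1)$ that tends to zero uniformly as $r\to0$. In particular $F=F_\epsilon$ is a minimal immersion of $\hat X$, and $\dist_F(\Sigma,\partial\hat X)>\ell$.

\emph{Step 3: the index.} Let $s$ be a smooth normal section supported in the interior of $\hat X$. On the copies of $Y$ define $u$ by Lemma~\ref{lm:local}, and elsewhere let $u=|s|$. Outside the copies of $Y$, the curvature terms in $Q$ are bounded independently of $r$, and $|\nabla^\perp s|\ge|\nabla u|$. Hence
\[
Q_{\hat X\setminus\Sigma}(s)\ge c\int_{\tilde X\setminus\Sigma}|\nabla u|^2-\big(C+o(1)r^{-2}\big)\int_{\tilde X\setminus\Sigma}u^2\,d\mu.
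\]
For small $r$, \eqref{eq:gap} gives
\[
Q(s)\ge Q_\Sigma(s)+\frac{c'}r\int_{\partial\Sigma}|s|^2,
\]
with $c'>0$ independent of $r$. As $r\to0$, the eigenvalues of the Robin form on the right converge to the Dirichlet eigenvalues of $f|_\Sigma$. So its $(k+1)$-st eigenvalue is positive for small $r$, and $\hat X$ has index at most $k$.

Let $\Sigma'$ be obtained from $\hat X$ by removing a thin collar. By the strict monotonicity of Dirichlet eigenvalues, its $(k+1)$-st eigenvalue is positive. Since it contains $\Sigma$, its index is $k$ and its nullity is zero.

\emph{Step 4: injectivity.} By (E1), the minimal normal graphs near $F$ form a Banach manifold, whose tangent space consists of the Jacobi fields. By (E2), these fields take arbitrary values at two distinct points. Immersions close to $F$ are injective on discs of a uniform size. By compactness there is a finite dimensional family $F^b$ through $F$ such that $(x,y,b)\mapsto F^b(x)-F^b(y)$ is transverse to $0$ off a neighborhood of the diagonal. As $n>4$, Sard's theorem shows that $F^b$ is injective for almost every small $b$. The other conclusions are open conditions.
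\end{proof}

\begin{theorem}\label{thm:approx}
Let $g$ be any Riemannian metric on $\R^n$, $n\ge5$, and let $B$ be an open Euclidean ball. Let $F_0:\Sigma_0\to(B,g)$ be a minimal immersion of a bordered surface, of index $k$ and nullity zero. Then there are a connected non-compact surface $\Sigma\supset\Sigma_0$ without boundary, orientable if and only if $\Sigma_0$ is, and a complete injective minimal immersion
\[
F:\Sigma\to(B,g)
\]
of index $k$, whose restriction to $\Sigma_0$ is as close to $F_0$ as desired in $C^\infty$.
\end{theorem}
\begin{remark}\label{rem:sharp}
The theorem is false for the flat metric when $n=3$ or $n=4$. A small disc in a catenoid has index and nullity zero, and it is not a limit of planes or of holomorphic curves. But complete oriented stable minimal surfaces are planes in $\R^3$ \cite{DP,FCS,P} and holomorphic curves in $\R^4$ \cite{R4}. In our proof the dimension enters decisively through Lemma~\ref{lm:model}, which needs three linearly independent null vectors $v_j$ normal to the surface.
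\end{remark}
\begin{proof}
Assume that $B=\{|y|_0<r_0\}$, and take $\delta_0,c_0,C_0$ from Lemma~\ref{lm:long}. Put $\delta_j=\delta/j$, with $\delta\le\delta_0$ so small that
\[
\sup|F_0|_0^2+(C_0+1)\sum_{j\ge1}\delta_j^2<r_0^2.
\]

Suppose that $F_{j-1}:\Sigma_{j-1}\to B$ has been constructed, with index $k$ and nullity zero. Apply Lemma~\ref{lm:long} to a slight enlargement of it, with $K=\Sigma_{j-1}$ and $\delta_j$ in place of $\delta$. For large $N$, the new immersion still has index $k$ and nullity zero on $\Sigma_{j-1}$. Proposition~\ref{pr:stab} then gives a bordered surface $\Sigma_j$ containing $\Sigma_{j-1}$ in its interior, and an injective minimal immersion $F_j$ of $\Sigma_j$, of index $k$ and nullity zero, with
\begin{gather*}
\dist_{F_j}(\Sigma_{j-1},\partial\Sigma_j)\ge c_0\delta_j/2,\\
\sup|F_j|_0^2\le\sup|F_{j-1}|_0^2+(C_0+1)\delta_j^2.
\end{gather*}
Moreover $F_j$ is as close as we wish to $F_{j-1}$ on $\Sigma_{j-1}$.

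Choose the approximations so good that $F_j$ converges smoothly on the compact subsets of $\Sigma=\bigcup\Sigma_j$ to a map $F$ with the following properties. It has the desired closeness to $F_0$. On each $\Sigma_j$, $j\ge1$, it is an injective immersion of index $k$, and it gives every curve at least half the length given by $F_j$. This is possible because each of these conditions holds in a neighborhood of $F_j$.

Then $F$ is an injective minimal immersion into $B$, of index $k$. A divergent path starting in $\Sigma_0$ runs from $\Sigma_{j-1}$ to $\partial\Sigma_j$ for every $j$. Its length is therefore at least $\frac{c_0}4\sum\delta_j=\infty$, and $F$ is complete. Orientability is preserved at each step.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Omega$ be a non-empty open subset of a Riemannian manifold of dimension $n\ge5$.
\begin{enumerate}
\item For every integer $k\ge0$, $\Omega$ contains a complete, non-compact, orientable, injectively immersed minimal surface of index $k$.
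\item $\Omega$ contains a complete, non-compact, non-orientable, injectively immersed stable minimal surface.
\end{enumerate}
\end{theorem}
\begin{remark}
In particular, in these dimensions no curvature condition bounds the intrinsic radius of a stable minimal surface of unrestricted topology. Also, the complement of a point in $\s^n$ is diffeomorphic to $\R^n$. So Theorem~\ref{thm:approx} applies to every bordered minimal surface of nullity zero in $\s^n$, $n\geq5$.
\end{remark}
\begin{proof}
We first find bordered examples in Euclidean space. In its standard isothermal coordinates $(x,y)$, the Jacobi operator of the helicoid in $\R^3\subset\R^n$ is the direct sum of $\Delta+2\operatorname{sech}^2x$ and $n-3$ copies of $\Delta$. For large $a$, the Dirichlet operator $-\partial_x^2-2\operatorname{sech}^2x$ on $[-a,a]$ has one negative eigenvalue $-\nu^2$, and the others are positive. Choose $b$ with $k<b\nu/\pi<k+1$. Then the rectangle $[-a,a]\times[0,b]$ has index $k$ and nullity zero, and the same holds after rounding its corners slightly.

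For (2), take a narrow band around an orientation reversing simple closed curve in Meeks' minimal M\"obius strip \cite{Me}. Its index and nullity are zero.

Now rescale the metric around a point of $\Omega$, so that it is nearly Euclidean on a large coordinate ball. By the implicit function theorem, slight enlargements of these surfaces persist as minimal immersions, and their index and nullity do not change. Theorem~\ref{thm:approx}, applied in a chart of $\Omega$, finishes the proof.
\end{proof}

\end{document}
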